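# Co-existentially closed continua: a model companion, a classification, and confluent images of the pseudo-arc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the theory of continua has a model companion, namely the theory of the pseudo-arc, and we classify its models topologically. Every nondegenerate hereditarily indecomposable tree-like continuum is such a model. It follows that every nondegenerate hereditarily indecomposable continuous image of a chainable continuum is a pseudo-arc.

## 1. Introduction

A *compactum* is a compact Hausdorff space, and a *continuum* is a nonempty connected compactum. Maps are continuous. Chainable and tree-like continua are understood to be metrizable. The pseudo-arc $\mathbb P$ is the unique nondegenerate hereditarily indecomposable chainable continuum [5].

Following Bankston [1], a surjection $f:Y\to X$ of compacta is *co-existential* if the codiagonal map from some ultracopower of $X$ factors as $fg$ with $g$ surjective. Equivalently, $f$ induces an existential embedding $C(X)\to C(Y)$ of C\*-algebras [7, Appendix]. A continuum is *co-existentially closed* (co-e.c.) if every map from a continuum onto it is co-existential. Let $T_{\rm conn}$ be the theory of the algebras $C(X)$ with $X$ a continuum.

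### Previous results

Bankston proved that every continuum is an image of a co-e.c. continuum, and that co-e.c. continua are indecomposable [1, 6.1 and 6.3]. In [1, 6.5(iv), (vi), (vii)] he asked for a model complete class of compacta that are not all Boolean, for a topological classification of co-e.c. continua, and whether they form a co-elementary class. The best later results are these.

- Co-e.c. continua are hereditarily indecomposable and one-dimensional (Bankston [2, Corollary 4.13]).
- The pseudo-arc is co-e.c., and $T_{\rm conn}$ has no model completion. If it has a model companion, that companion is $\mathrm{Th}(C(\mathbb P))$ (Eagle, Goldbring and Vignati [7]). Existence remained open; see [8] and [10, Question 6.6].
- If $X$ is co-e.c., then $C(X)$ is approximately algebraically closed and $\check H^1(X)$ is divisible (Eagle and Lau [8]). Lau and Marin-Marquez [13] expressed the first condition in terms of the fundamental pro-group. The pseudo-arc was the only known concrete example.

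### New results

**Theorem A.** *The theory $T_{\rm conn}$ has a model companion. A continuum is co-e.c. if and only if it is co-elementarily equivalent to $\mathbb P$. The theory of $C(\mathbb P)$ is model complete and decidable.*

**Theorem B.** *A nondegenerate continuum $X$, metrizable or not, is co-e.c. if and only if*

- **(H)** *$X$ is hereditarily indecomposable;*
- **(D)** *every monotone Hausdorff image of $X$ has covering dimension at most one;*
- **(F)** *every finite-sheeted covering of $X$ is trivial.*

These theorems answer Bankston's three questions above.

**Corollary C.** *Every nondegenerate hereditarily indecomposable tree-like continuum is co-e.c. So is the universal pseudo-solenoid.*

This settles two problems of [8]: whether the universal pseudo-solenoid is co-e.c., and whether some planar continuum other than $\mathbb P$ is co-e.c. For the latter, take Ingram's non-chainable examples [12].

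A surjection is *confluent* if each component of the preimage of each subcontinuum $K$ maps onto $K$.

**Theorem D.** *Every nondegenerate hereditarily indecomposable continuous image of a chainable continuum is a pseudo-arc. In particular, every nondegenerate confluent image of $\mathbb P$ is a pseudo-arc.*

The first assertion answers a question usually attributed to Mohler. The second is the pseudo-arc case of Lelek's problem [14] on confluent images of chainable continua, recorded as open in [3]. It was known for open maps [18]. We do not settle Lelek's problem for arbitrary chainable continua. Continua of span zero are images of chainable continua [17], so Theorem D extends the theorem of Hoehn and Oversteegen [11] that $\mathbb P$ is the only nondegenerate hereditarily indecomposable continuum of span zero.

### Background

A family of sets has *order at most two* if no point lies in three of its members. A *cube* is a power of $[0,1]$. We use standard continuum and dimension theory [9, 16], in particular these two facts.

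- *Swelling.* Finitely many closed sets in a compactum have arbitrarily small open neighbourhoods with the same nerve.
- *Cut-wire theorem.* If no subcontinuum of a compactum meets both of two closed sets, then a clopen set separates them.

We also use two published theorems.

- (Wilson [19]) The Menger curve admits a light open map onto every nondegenerate Peano continuum.
- (McLean [15]) Confluent images of tree-like continua are tree-like.

## 2. Co-existential maps in finite terms

A *pattern* on a compactum $X$ consists of a reflexive symmetric relation $\Gamma$ on $\{1,\dots,n\}$, closed sets $A_i$, and open sets $U_i\supseteq A_i$. A *solution* is a cover of $X$ by nonempty closed sets $C_i\subseteq U_i$ such that $C_i\cap C_j=\emptyset$ whenever $ij\notin\Gamma$.

The pattern *comes from* a surjection $f:Y\to X$ if $Y$ has a cover by nonempty closed sets $B_i$ such that $f(B_i)\subseteq A_i$, and $B_i\cap B_j=\emptyset$ whenever $ij\notin\Gamma$.

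In the formulas below, variables range over maps into $[0,1]$, and $\wedge,\vee$ denote pointwise minimum and maximum. Such a variable can be written as $z^*z$ with $\|z\|\le1$. The lattice operations are effective uniform limits of polynomials. Our formulas are therefore effective uniform limits of quantifier-free C\*-algebra formulas.

A tuple $a=(a_1,\dots,a_n)$ *defines* the pattern with $A_i=\{a_i\le1/3\}$ and $U_i=\{a_i<2/3\}$. It is *adapted* to a given pattern if $a_i=0$ on $A_i$ and $a_i=1$ off $U_i$. Every pattern has an adapted tuple.

Let $\sigma_\Gamma(a,c)$ be the maximum of all the numbers
$$\Big\|1-\bigvee_i c_i\Big\|,\qquad 1-\|c_i\|,\qquad \|c_i\wedge(3a_i-2)_+\|,\qquad \|c_i\wedge c_j\|\quad(ij\notin\Gamma).$$
It has two properties.

- **(S1)** If the pattern defined by $a$ has a solution, then $\sigma_\Gamma(a,c)=0$ for some $c$. This follows by swelling and Urysohn's lemma.
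- **(S2)** If $a$ is adapted to a pattern and $\sigma_\Gamma(a,c)<1/2$, then the sets $\{c_i\ge1/2\}$ solve that pattern.

**Lemma 2.1.** *For a surjection $f:Y\to X$ of compacta, the following are equivalent.*

(a) *$f$ is co-existential.*

(b) *Every pattern that comes from $f$ has a solution.*

(c) *For every map $g$ from $Y$ to a cube $E$, the set $G=\{(f(y),g(y)):y\in Y\}$ is a Vietoris limit of graphs of maps $X\to E$.*

*In (c) it suffices to consider finite-dimensional cubes.*

*Proof.* (a)⇒(b). Let $a$ be adapted to the pattern. The sets $B_i$ solve the pattern on $Y$ defined by $af$. By (S1) and existentiality, $\inf_c\sigma_\Gamma(a,c)=0$ in $C(X)$. Apply (S2).

(b)⇒(c). Let $W\supseteq G$ be open, and let $W_1,\dots,W_r$ be open sets meeting $G$. We need a graph in $W$ that meets every $W_j$. After shrinking, these sets depend on finitely many coordinates of $E$. So assume that $E$ is finite-dimensional, with the supremum metric.

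By compactness there are $\varepsilon>0$, a closed cover $B_1,\dots,B_n$ of $Y$, points $y_i\in B_i$, and open sets $U_i\supseteq f(B_i)$ such that $\operatorname{diam}g(B_i)<\varepsilon/2$ and
$$U_i\times\{v\in E:\|v-g(y_i)\|<\varepsilon\}\subseteq W.$$
By including suitable singletons among the $B_i$, we can arrange that each $W_j$ contains one of these boxes.

Put $A_i=f(B_i)$, and let $ij\in\Gamma$ when $B_i\cap B_j\ne\emptyset$. Swell a solution to an open cover by sets $V_i\subseteq U_i$, and take a subordinate partition of unity $(\rho_i)$. Set $s=\sum_i\rho_i\,g(y_i)$. For $x\in V_i$, the point $s(x)$ is a convex combination of points $g(y_j)$ with $ij\in\Gamma$. So the graph of $s$ over the nonempty set $V_i$ lies in the $i$th box.

(c)⇒(a). Let $a$ be a tuple in $C(X)$, and let $g$ be a tuple in the unit ball of $C(Y)$. Then $g$ maps into a closed polydisc, which is homeomorphic to a finite-dimensional cube. Let the graphs of maps $s_\alpha$ into this polydisc converge to $G$. Then $\|p(a,s_\alpha)\|\to\|p(af,g)\|$ for every \*-polynomial $p$. Hence each existential formula has the same value at $a$ as at $af$. ∎

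## 3. The model companion

An *obstruction* to a pattern is a family of closed sets $D_i^k\subseteq X$, for $1\le i\le n$ and $1\le k\le n+2$, such that:

- **(O1)** $A_i\subseteq\bigcup_kD_i^k$ for each $i$;
- **(O2)** $D_i^k\cap D_j^l=\emptyset$ whenever $ij\in\Gamma$ and $k\ne l$;
- **(O3)** for each $k$, either some $D_i^k$ is empty or $\bigcup_iD_i^k\ne X$.

The size of an obstruction depends only on $n$. This makes the next criterion first-order.

**Proposition 3.1.** *A continuum $X$ is co-e.c. if and only if every pattern on $X$ has a solution or an obstruction.*

*Proof.* Suppose the condition holds, and let $f$ map a continuum $Y$ onto $X$. By Lemma 2.1, it suffices to show that a pattern coming from $f$ has no obstruction. Given an obstruction, put
$$Y^k=\bigcup_i\big(B_i\cap f^{-1}(D_i^k)\big).$$
These closed sets cover $Y$ by (O1), and they are pairwise disjoint by (O2). So only one of them, say $Y^k$, is nonempty. Then $f(B_i)\subseteq D_i^k$ for all $i$, contradicting (O3).

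Conversely, let $X$ be co-e.c. and fix a pattern. With $e_1,\dots,e_n$ the standard basis of $\mathbb R^n$, consider the compactum
$$Z=\bigcup_{ij\in\Gamma}(A_i\cap A_j)\times[e_i,e_j]\subseteq X\times\mathbb R^n$$
and its projection $\pi:Z\to X$.

Pick $x_1\in X$. The fibre $\pi^{-1}(x_1)$ is a graph with at most $n$ vertices, so it meets at most $n$ components of $Z$. Since $X$ is indecomposable [1, 6.3], its proper subcontinua are nowhere dense. We can therefore pick $x_2\in X$ outside the projections of all those components that meet $\pi^{-1}(x_1)$ and do not project onto $X$. Then every component meeting both fibres projects onto $X$. Put
$$Z_i=A_i\times\{e_i\}\quad(i\le n),\qquad Z_{n+1}=\pi^{-1}(x_1),\qquad Z_{n+2}=\pi^{-1}(x_2).$$

Suppose some component $Y$ of $Z$ meets all $n+2$ of these sets. Then $\pi(Y)=X$. The sets $B_i=\{(x,v)\in Y:v_i\ge1/2\}$ show that the pattern comes from $\pi|Y$, so it has a solution.

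Otherwise, each component of $Z$ has a clopen neighbourhood missing some $Z_k$. By compactness there is a clopen partition $Z=Z^1\sqcup\dots\sqcup Z^{n+2}$, with empty pieces allowed, such that $Z^k\cap Z_k=\emptyset$. Put
$$D_i^k=\{x:(x,e_i)\in Z^k\}.$$
Conditions (O1) and (O3) are immediate. If $ij\in\Gamma$ and $x\in D_i^k\cap D_j^l$, then the segment $\{x\}\times[e_i,e_j]$ lies in $Z$, so $k=l$. This gives (O2). ∎

**Proof of Theorem A.** Let $\omega_\Gamma(a,d)$ be the maximum of all the numbers
$$\Big\|(1-3a_i)_+\wedge\Big(1-\bigvee_k d_i^k\Big)\Big\|,\qquad \|d_i^k\wedge d_j^l\|\quad(ij\in\Gamma,\ k\ne l),$$
$$\min\Big\{1-\Big\|1-\bigvee_i d_i^k\Big\|,\ \|d_1^k\|,\dots,\|d_n^k\|\Big\}.$$
If the pattern defined by $a$ has an obstruction, then Urysohn functions supported close to the sets $D_i^k$ give $\omega_\Gamma(a,d)=0$. If $a$ is adapted to a pattern and $\omega_\Gamma(a,d)<1/2$, then the sets $\{d_i^k\ge1/2\}$ form an obstruction to it.

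Together with (S1), (S2) and Proposition 3.1, this shows that a continuum $X$ is co-e.c. exactly when $C(X)$ satisfies, for every $\Gamma$,
$$\sup_a\ \min\Big\{\inf_c\sigma_\Gamma(a,c),\ \inf_d\omega_\Gamma(a,d)\Big\}=0.\tag{1}$$

Thus the existentially closed models of the universal theory $T_{\rm conn}$ form an elementary class. Its theory is model complete by Robinson's test (compare [1, 5.1]), and it is the model companion of $T_{\rm conn}$.

Given co-e.c. continua $X$ and $X'$, choose a co-e.c. continuum mapping onto $X\times X'$. Its maps onto $X$ and $X'$ are co-elementary, so the companion is complete. Since $\mathbb P$ is co-e.c. [7], the companion is $\mathrm{Th}(C(\mathbb P))$.

Finally, use the countable language with Gaussian rational scalars. The usual axioms of $T_{\rm conn}$ [7, Remark 1.2], together with effective approximations to (1), give a recursive axiomatization. A complete recursively axiomatized continuous theory is decidable, in the sense that the values of sentences are uniformly computable reals [4]. ∎

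## 4. Approximate sections

This section proves the metrizable case of sufficiency in Theorem B. Hoehn and Oversteegen [11] also derive approximate lifts from hereditary indecomposability, in their case into separators of the product of a graph and an interval. Here we lift through an arbitrary surjection of continua.

**Theorem 4.1.** *Let $X$ be a nondegenerate metrizable continuum satisfying (H), (D) and (F). Let $E$ be a finite-dimensional cube, and let $Y\subseteq X\times E$ be a continuum whose projection $\pi:Y\to X$ is onto. Then $Y$ is a Vietoris limit of graphs of maps $X\to E$.*

The proof considers a minimal subcontinuum over which there are too few approximate sections. Over its large proper subcontinua, the classes of sections form a finite covering space. Condition (F) lets us select one sheet, and (D) lets us glue sections along it.

Fix $X$, $E$ and $Y$ as in the theorem, and fix an open set $W\supseteq Y$ in $X\times E$. Write $Y_A=Y\cap(A\times E)$.

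### Whitney levels

By (H), **two subcontinua of $X$ that meet are nested**.

Give the space of subcontinua of $X$ the Hausdorff metric; "near" refers to this metric. Let $\mu$ be a Whitney map on this space. Thus $\mu$ is continuous, vanishes on singletons, and is strictly increasing under inclusion.

For $x\in X$ and $0\le t\le\mu(X)$, there is exactly one subcontinuum $K(x,t)$ containing $x$ with $\mu$-value $t$. Existence follows from order arcs, and uniqueness from nesting. By uniqueness and compactness, $K(x,t)$ depends continuously on $x$.

For a subcontinuum $L$ and $t\le\mu(L)$, the *level*
$$T=\{K\subseteq L:\mu(K)=t\}$$
is therefore a partition of $L$. The map $q:L\to T$ given by $q(x)=K(x,t)$ is a monotone surjection. As $t\to\mu(L)$, the members of $T$ converge uniformly to $L$.

**Lemma 4.2.** *Every such level $T$ has dimension at most one and satisfies (F).*

*Proof.* The level $T$ is a closed subset of the corresponding level of $X$, so $\dim T\le1$ by (D). Also $\dim X\le1$.

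Consider a finite covering of $L$. For every sufficiently fine finite open cover $\mathcal U$ of $X$, the covering has trivializations over the sets $U\cap L$ with constant transition permutations. Choose $\mathcal U$ of order at most two. There is then no cocycle condition on triple overlaps. So the same permutations, with the identity on overlaps missing $L$, extend the covering to $X$. By (F), it is trivial.

Now let $\widetilde T\to T$ be a finite covering. Its pullback to $L$ is trivial. Each section of the pullback, viewed as a map $L\to\widetilde T$, is constant on the connected fibres of $q$. These sections descend to $T$ and trivialize $\widetilde T$. ∎

The next fact is due to Cook [6]. Its proof applies to any map from a metrizable continuum onto a hereditarily indecomposable one.

**Lemma 4.3.** *The map $\pi:Y\to X$ is confluent.*

*Proof.* Suppose $K$ is a subcontinuum and $C$ is a component of $Y_K$ with $\pi(C)\ne K$. Then $C\ne Y$. Boundary bumping gives a subcontinuum $C'\supsetneq C$ of $Y$ so close to $C$ that $K\not\subseteq\pi(C')$. Nesting forces $\pi(C')\subseteq K$, contradicting the maximality of $C$. ∎

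### Sections and their classes

A *section* over a closed set $A\subseteq X$ is a map $s:A\to E$ whose graph lies in $W$. By Tietze's theorem, it extends to a section over a closed neighbourhood of $A$. Its *tube* is
$$\tau(s)=\{(x,v)\in A\times E:\{x\}\times[s(x),v]\subseteq W\},$$
which is open in $A\times E$. Sections $s$ and $s'$ *touch at* $x$ if $\{x\}\times[s(x),s'(x)]\subseteq W$. This is an open condition on $x$.

Let $K$ be a subcontinuum. A *chain over $K$* is a sequence $s_0,\dots,s_m$ of sections defined on $K$ in which each two consecutive terms touch at some point of $K$. Repetitions are allowed. We write $s_0\sim_Ks_m$ in this case, and $[s]_K$ for the resulting equivalence class of $s|K$.

Extending the intermediate terms of a chain to a neighbourhood of $K$ gives:

**(P)** *If $s,s'$ are sections over a neighbourhood of $K$ and $s\sim_Ks'$, then a single sequence from $s$ to $s'$ is a chain over every subcontinuum sufficiently near $K$.*

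The following switching lemma is a standard use of the cut-wire theorem.

**Lemma 4.4.** *Let $s_0,s_1$ be sections over $A$, and let $F_0,F_1\subseteq A$ be disjoint closed sets. Suppose every continuum in $A$ that meets both $F_0$ and $F_1$ contains a point where $s_0$ and $s_1$ touch. Then there is a map $\beta:A\to[0,1]$, equal to $i$ on $F_i$, such that $(1-\beta)s_0+\beta s_1$ is a section.*

*Proof.* Let $O$ be the set of touching points. The cut-wire theorem gives a map $A\setminus O\to\{0,1\}$ equal to $i$ on $F_i\setminus O$. Extend it by the value $i$ on $F_i$, and then to all of $A$ by Tietze's theorem. ∎

**Lemma 4.5.** *Let $K\subseteq K'$ be subcontinua, and let $s,s'$ be sections over $K'$. If $s\sim_Ks'$, then $s\sim_{K'}s'$.*

*Proof.* We first show that a section $u$ over $K$ extends over $K'$ if it touches some section $w$ over $K'$. Extend $u$ over a closed neighbourhood $N$ of $K$ in $K'$. A continuum in $N$ that meets both $K$ and the boundary of $N$ in $K'$ contains $K$, by nesting. It therefore contains a touching point. Lemma 4.4 gives a section over $N$ equal to $u$ on $K$ and to $w$ on the boundary. Extend it by $w$ outside $N$.

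Now take a chain over $K$ from $s$ to $s'$. Starting from $s$, extend its terms successively over $K'$. The last extension agrees with $s'$ on $K$, so it touches $s'$. ∎

**Lemma 4.6.** *Let $q:L\to T$ be the map onto a level, and let $M\subseteq T$ be closed. Let $s_0,\dots,s_m$ be sections over $q^{-1}(M)$ that form a chain over every $K\in M$. For each map $\varphi:M\to[0,m]$ there is a section $s$ over $q^{-1}(M)$ such that $s\sim_Ks_0$ for all $K\in M$, and $s|K=s_i|K$ whenever $\varphi(K)=i$.*

*Proof.* Put $\psi=\varphi q$. For $1\le i\le m$, let $C$ be a continuum in $\psi^{-1}[i-1,i]$ that meets both $\psi^{-1}(i-1)$ and $\psi^{-1}(i)$. It lies in no single member of $M$, so by nesting it contains one. Hence it contains a point where $s_{i-1}$ and $s_i$ touch.

Apply Lemma 4.4 on each set $\psi^{-1}[i-1,i]$ and paste the results. Over any $K\in M$, the resulting section has the form $(1-\beta)s_{i-1}+\beta s_i$ for a single $i$. It touches $s_i$ wherever $s_{i-1}$ does. ∎

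### Counting classes

Let $s$ be a section over $K$, and let $(x,v)\in\tau(s)$. Choose $\beta:K\to[0,1]$ with $\beta(x)=1$ and with support in the open set $\{x':(x',v)\in\tau(s)\}$. Then $(1-\beta)s+\beta v$ is a section through $(x,v)$. It touches every section whose tube contains $(x,v)$. Thus **sections over $K$ whose tubes meet are equivalent**.

Call a subcontinuum $K$ *good* if the tubes of sections over $K$ cover $Y_K$. Singletons are good.

If $K$ is good, each $y\in Y_K$ determines a class $[y]_K$, namely the class of any section whose tube contains $y$. Call these classes *live*. The function $y\mapsto[y]_K$ is locally constant on the compact set $Y_K$. So the number $d(K)$ of live classes is finite and positive.

**Lemma 4.7.** *Let $K$ be good. There are sections $s_1,\dots,s_{d(K)}$ over a neighbourhood of $K$ such that every $K'$ sufficiently near $K$ is good and has all its live classes among the $[s_i]_{K'}$. In particular, $d(K')\le d(K)$.*

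*Proof.* Cover $Y_K$ by the tubes of finitely many sections, each tube meeting $Y_K$. Extend these sections to a neighbourhood of $K$. By compactness, their tubes cover $Y_N$ for some smaller neighbourhood $N$. So each subcontinuum of $N$ is good, and these sections represent all its live classes. Over $K$ they fall into exactly $d(K)$ classes. By (P), the finitely many equivalences among them persist near $K$. Keep one section from each class. ∎

**Lemma 4.8.** *If $K\subseteq K'$ are good, then $d(K')\le d(K)$.*

*Proof.* By Lemma 4.5, the assignment $[y]_K\mapsto[y]_{K'}$, for $y\in Y_K$, is well defined. The function $y\mapsto[y]_{K'}$ is constant on each component of $Y_{K'}$. Each such component meets $Y_K$, by Lemma 4.3. So the assignment maps onto the live classes over $K'$. ∎

**Proposition 4.9.** *The continuum $X$ is good.*

*Proof.* Suppose not. By Lemma 4.7, the subcontinua that are not good form a nonempty compact family. Choose a member $L$ with least $\mu$-value. Then $L$ is nondegenerate, and all its proper subcontinua are good. Fix $y\in Y_L$. We construct a section over $L$ whose tube contains $y$. Since $y$ is arbitrary, this is a contradiction.

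*Step 1: the count is constant on some level.* Let $d$ be the minimum of $d(K)$ over the proper subcontinua $K$ of $L$. Suppose it is attained at $K_0$, and put $t_0=\mu(K_0)$. By Lemma 4.7 and minimality, the nonempty set
$$O=\{x\in L:d(K(x,t_0))=d\}$$
is open in $L$.

Choose $t\in[t_0,\mu(L))$ so large that every member of the level $T$ of $L$ at height $t$ meets $O$. Each $K\in T$ then contains $K(x,t_0)$ for some $x\in O$. By Lemma 4.8 and minimality, $d(K)=d$. Let $q:L\to T$ be the level map.

*Step 2: a continuous choice of class.* Put
$$\widetilde T=\{(K,c):K\in T,\ c\text{ a live class over }K\}.$$
Fix $K\in T$, and take $s_1,\dots,s_d$ from Lemma 4.7. For $K'$ in a small neighbourhood of $K$ in $T$, there are exactly $d$ live classes over $K'$, and all of them are among the $[s_i]_{K'}$. So the $[s_i]_{K'}$ are distinct and live.

The maps $(K',i)\mapsto(K',[s_i]_{K'})$ are therefore local trivializations of $\widetilde T$. Their transition permutations are locally constant, by (P). They make $\widetilde T$ a $d$-sheeted covering of $T$, and this covering is trivial by Lemma 4.2.

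Let $K_y\in T$ contain $\pi(y)$. Choose a sheet $K\mapsto c(K)$ with $c(K_y)=[y]_{K_y}$.

For closed $M\subseteq T$, call a section over $q^{-1}(M)$ *admissible on $M$* if it represents $c(K)$ for every $K\in M$. By (P) and the description of the trivializations, a section defined around $K$ that represents $c(K)$ also represents $c(K')$ for all nearby $K'\in T$. Hence a section admissible on $M$ extends to one admissible on a closed neighbourhood of $M$. In particular, each point of $T$ has a closed neighbourhood carrying an admissible section.

*Step 3: gluing.* We claim that if $s$ is admissible on $M$ and $s'$ is admissible on $M'$, then $s$ extends to a section admissible on $M\cup M'$.

Extend $s$ and $s'$ to sections over neighbourhoods of their domains. Let $N$ be a closed neighbourhood of $M$ on which $s$ is admissible. Since $\dim T\le1$, there is an open set $V\subseteq T$ with
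$$M\subseteq V,\qquad \overline V\subseteq\operatorname{int}N,\qquad \dim\partial V\le0.$$
Put $M''=M'\setminus V$ and $S=M''\cap\overline V$. Then $S$ is a compact subset of $\partial V$, and $s\sim_Ks'$ for every $K\in S$.

By (P) and $\dim S\le0$, we can cover $S$ by finitely many relatively open sets $R_1,\dots,R_p\subseteq M''$ with two properties:

- their closures are pairwise disjoint and contained in $N$;
- for each $j$, a single sequence from $s$ to $s'$ is a chain over every $K\in\overline{R_j}$.

By repeating terms, give these sequences a common length $m\ge1$. Choose a map $\varphi:M''\to[0,m]$ equal to $0$ on $S$ and to $m$ outside $\bigcup_jR_j$. Apply Lemma 4.6 on each $\overline{R_j}$.

The resulting sections agree with $s$ over $\overline{R_j}\cap\overline V$, which is contained in $S$. They agree with $s'$ over $\overline{R_j}\setminus R_j$. So they paste with $s$ over $\overline V$, and with $s'$ over the closed set $M''\setminus\bigcup_jR_j$, which misses $\overline V$. The result is admissible on $\overline V\cup M''\supseteq M\cup M'$. This proves the claim.

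Start with a section over $K_y$ whose tube contains $y$. It is admissible on $\{K_y\}$. Finitely many closed sets carrying admissible sections cover $T$. Finitely many applications of the claim therefore extend our section over $L$, as required. ∎

**Proof of Theorem 4.1.** Let $W_1,\dots,W_r$ be open sets meeting $Y$. Since $X$ is good, for each $j$ some section over $X$ passes through a point of $Y\cap W_j$. Since $Y$ is connected, there is only one live class over $X$. So there is a chain $s_0,\dots,s_m$ over $X$ such that each $W_j$ meets the graph of some term $s_{i_j}$.

Consider the touching sets of consecutive terms, and the sets $\{x:(x,s_{i_j}(x))\in W_j\}$. These are finitely many nonempty open subsets of $X$. Choose $t<\mu(X)$ so large that every member of the level $T$ of $X$ at height $t$ meets all of them.

The continuum $T$ is nondegenerate, so there is a surjection $\varphi:T\to[0,m]$. Lemma 4.6 gives a section over $X$ that agrees with each $s_i$ on some member of $T$. Its graph lies in $W$ and meets every $W_j$. ∎

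## 5. The classification

A nonempty clopen subset of a finite covering of a continuum is again a covering. So (F) is equivalent to the statement that every connected finite covering has one sheet.

**Lemma 5.1.** *Let $f:Y\to X$ be a co-existential map of continua.*

(i) *If $p:Z\to X$ is a connected finite covering and $f$ lifts to $Z$, then $p$ has one sheet.*

(ii) *Let $q:X\to T$ be a monotone surjection of continua. Suppose $qf=hg$, where $g:Y\to Z$ is a map into a compactum and $h:Z\to T$ is light. Let $\mathcal O$ be a finite open cover of $T$. If $h^{-1}\mathcal O$ has a finite open refinement of order at most two, then so does $\mathcal O$.*

*Proof.* (i) Let $\rho:Z\to E=[0,1]^k$ be a partition of unity subordinate to open sets on which $p$ is injective. Distinct points in one fibre of $p$ have $\rho$-images at $\ell^1$-distance $2$. Put
$$W=\{(x,v):\|v-\rho(z)\|_1<1\text{ for some }z\in p^{-1}(x)\}.$$
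The point $z$ is unique. By local triviality, $W$ is open and $z$ depends continuously on $(x,v)$.

Apply Lemma 2.1(c) to the composite of $\rho$ with the lift of $f$. We get a map $X\to E$ with graph in $W$, and hence a continuous right inverse of $p$. Its image is clopen, so it is all of $Z$.

(ii) Embed $Z$ in a cube $E$. Shrink the given refinement to a closed cover, and swell it in $E$. This gives a finite family $\mathcal V$ of open subsets of $E$ that covers $Z$ and has order at most two, together with sets $O_V\in\mathcal O$ such that $h(\overline V\cap Z)\subseteq O_V$.

By Lemma 2.1(c), take a net of maps $s_\alpha:X\to E$ whose graphs converge to $G=(f,g)(Y)$. We claim that eventually:

1. $s_\alpha(x)\in V\in\mathcal V$ implies $q(x)\in O_V$;
2. for every $t\in T$, the set $s_\alpha(q^{-1}(t))$ lies in a member of $\mathcal V$.

The first assertion holds because each closed set $q^{-1}(T\setminus O_V)\times\overline V$ misses $G$.

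Suppose the second fails along a subnet, at points $t_\alpha$. Pass to a further subnet along which $t_\alpha\to t$ and the graphs of $s_\alpha|q^{-1}(t_\alpha)$ converge. Their limit is a continuum in $G\cap(q^{-1}(t)\times E)$. Its projection to $E$ lies in $h^{-1}(t)$, so it is a single point. That point lies in some $V\in\mathcal V$. Then $s_\alpha(q^{-1}(t_\alpha))\subseteq V$ eventually, a contradiction.

For an $\alpha$ satisfying both assertions, the open sets $\{t:s_\alpha(q^{-1}(t))\subseteq V\}$, for $V\in\mathcal V$, form the required refinement. ∎

**Proof of Theorem B.** *Necessity.* Let $X$ be co-e.c. Condition (H) is [2, Corollary 4.13]. Condition (F) follows from Lemma 5.1(i) with $f=p$.

For (D), let $q:X\to T$ be a monotone surjection, and let $\mathcal O$ be a finite open cover of $T$. Using a partition of unity, choose a map $\varphi:T\to[0,1]^k$ such that the pullback of some finite open cover of the cube refines $\mathcal O$. Wilson's theorem gives a light open surjection $w:\mathbb M\to[0,1]^k$ from the Menger curve. Put
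$$Z=\{(t,z)\in T\times\mathbb M:\varphi(t)=w(z)\},\qquad Y_0=\{(x,z)\in X\times\mathbb M:\varphi q(x)=w(z)\}.$$
The projection $h:Z\to T$ is light. Since $\dim\mathbb M=1$, the cover $h^{-1}\mathcal O$ has a finite open refinement of order at most two.

The projection $Y_0\to X$ is open, so it maps each nonempty clopen set onto $X$. By compactness, it maps each component $Y$ of $Y_0$ onto $X$. Apply Lemma 5.1(ii) to such a projection $f:Y\to X$, with $g(x,z)=(q(x),z)$. Then $\mathcal O$ has a finite open refinement of order at most two. Hence $\dim T\le1$.

*Sufficiency.* If $X$ is metrizable, apply Theorem 4.1 to the continua $G$ of Lemma 2.1(c).

In general, Bankston's Löwenheim–Skolem theorem [1, 3.1] gives a co-elementary map $f$ from $X$ onto a nondegenerate metrizable continuum $X_0$. We check the three conditions for $X_0$.

- (H) is preserved by co-existential maps [1, 2.5(v)].
- A connected finite covering of $X_0$ pulls back to a trivial covering of $X$, so $f$ lifts to it. Lemma 5.1(i) gives (F).
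- Given a monotone surjection $q:X_0\to T$, take the monotone–light factorization $qf=hg$. Its middle space has dimension at most one, by (D) for $X$. Lemma 5.1(ii) gives $\dim T\le1$.

So $X_0$ is co-e.c., and by Theorem A so is $X$. ∎

## 6. Applications

**Proof of Corollary C.** Let $X$ be tree-like. Monotone surjections are confluent, so McLean's theorem gives (D). A finite covering of $X$ has constant transition permutations on a sufficiently fine open cover. We may choose this cover so that its nerve is a tree. Relabelling the sheets along the tree trivializes the covering, which gives (F). Theorem B now proves the first assertion.

The universal pseudo-solenoid $\mathbb S$ is a hereditarily indecomposable inverse limit of circles. Its bonding maps have nonzero degrees, and every prime divides infinitely many of these degrees.

A $d$-sheeted covering of $\mathbb S$ has constant transition permutations on a fine cover pulled back from an order-two cover of one of the circles. It is therefore pulled back from a $d$-sheeted covering of that circle. The latter becomes trivial after pulling back along a composite bonding map whose degree is divisible by $d!$. This gives (F).

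Proper subcontinua of $\mathbb S$ are chainable. A nondegenerate monotone image $T$ of $\mathbb S$ is the union of two proper closed subsets. Each component of either subset is a monotone image of a proper subcontinuum of $\mathbb S$, so it has dimension at most one. The dimension of a compactum is the supremum of the dimensions of its components. The sum theorem therefore gives $\dim T\le1$, which is (D). ∎

**Proof of Theorem D.** Let $f$ map a chainable continuum $Y$ onto a nondegenerate hereditarily indecomposable continuum $X$. The map $f$ is confluent by Cook's theorem (Lemma 4.3). So $X$ is tree-like by McLean's theorem, and $f$ is co-existential by Corollary C.

Co-existential maps are known to preserve chainability (see [3]); here is the argument. Given $\varepsilon>0$, cover $Y$ by nonempty closed sets $B_1,\dots,B_n$ such that $\operatorname{diam}f(B_i)<\varepsilon$, and $B_i\cap B_j=\emptyset$ for $|i-j|>1$. Choose open sets $U_i\supseteq f(B_i)$ of diameter less than $\varepsilon$. By Lemma 2.1(b), the corresponding pattern has a solution. Swelling that solution gives an open chain cover of $X$ of mesh less than $\varepsilon$. Thus $X$ is chainable, and it is a pseudo-arc by Bing's theorem.

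For the second assertion, let $f:\mathbb P\to X$ be confluent. Suppose subcontinua $K$ and $K'$ of $X$ share a point $f(y)$. The components of $f^{-1}(K)$ and $f^{-1}(K')$ through $y$ are nested, and they map onto $K$ and $K'$. So $K$ and $K'$ are nested. Hence $X$ is hereditarily indecomposable, and the first assertion applies. ∎
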